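\documentclass[leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dv}{div}

\title{\Large\bf Multiple fibres in mixed characteristic\\ and a theorem of Iitaka}
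\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the plurigenera $P_m$, $m\ge 2$, are constant in every smooth projective family of surfaces over a discrete valuation ring of mixed characteristic $(0,p)$ whose absolute ramification index $e$ satisfies $2e<p-1$, and we give counterexamples for every other pair $(p,e)$. The proof controls the multiple fibres of the canonical fibration through the tame inertia weights of finite flat group schemes. It applies in any dimension to good minimal models of Kodaira dimension at most one. It also shows that, for $p\ge5$, a minimal properly elliptic surface with a wild fibre has no projective lift to the Witt vectors.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a discrete valuation ring with fraction field $K$ of characteristic $0$ and residue field $k$ of characteristic $p>0$. Fix a uniformizer $\pi$, normalize the valuation by $v(\pi)=1$, and put $e:=v(p)$. By a \emph{family} we mean a smooth projective $R$-scheme $X$ with geometrically connected fibres. We write $\omega$ for its relative canonical bundle and $P_m:=h^0(\omega^m)$ for the plurigenera of its fibres. Semicontinuity gives $P_m(X_k)\ge P_m(X_K)$.

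Over a complex base, plurigenera are constant. This was proved by Iitaka \cite{Iit} for surfaces, by Levine \cite{Lev} when the canonical bundle is semiample, and by Siu \cite{Siu} for all smooth projective families. Over $R$, Katsura--Ueno \cite[Thm.~9.1]{KU} showed that the Kodaira dimension is constant in a family of surfaces. The plurigenera, however, can jump: there are examples among Enriques surfaces \cite{Lang} and elliptic surfaces \cite{KU}, and Suh \cite{Suh} showed that $P_1$ can jump for surfaces of general type, even when $e=1$. The positive results of Egbert--Hacon \cite{EH} and Bernasconi--Brivio--Stigant \cite{BBS} concern sufficiently divisible $m$, and need extra assumptions in Kodaira dimension one. In that Kodaira dimension Brivio \cite{Bri20} found surface pairs for which all sufficiently divisible plurigenera jump. See also \cite{Bri22} for good minimal models of higher dimension.

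This leaves the problem of deciding over which rings Iitaka's theorem holds for every $m\ge2$. As far as we know, it was open even for $R=W(k)$. We solve it here.

\begin{thm}\label{main}
\begin{enumerate}
\item[(1)] Assume $2e<p-1$. For every family of surfaces $X$ over $R$ we have
\[
P_m(X_k)=P_m(X_K)\qquad\text{for all } m\ge 2.
\]
The same holds for $m=1$ if $X_K$ is not of general type.
\item[(2)] Assume $2e\ge p-1$, that $R$ is complete, and that $k$ is algebraically closed. For every $N$ there is a family $X$ over $R$ of minimal surfaces of Kodaira dimension one such that $P_m(X_k)\ge P_m(X_K)+N$ for all $m\ge2$ whose residue modulo $p$ lies in $[1,p/2]$.
\end{enumerate}
\end{thm}

In particular, for algebraically closed $k$, the higher plurigenera of surfaces are invariant over $W(k)$ if and only if $p\ge5$. For surfaces of general type, part (1) follows from a vanishing theorem of Ekedahl \cite{Eke}. The new case is Kodaira dimension one, and there our argument works in every dimension.

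\begin{thm}\label{higher}
Assume $2e<p-1$. Let $X$ be a family such that $\omega_{X_k}$ is nef and $\omega_{X_K}$ is semiample, and such that $X_K$ has Kodaira dimension at most one. Then $P_m(X_k)=P_m(X_K)$ for all $m\ge2$.
\end{thm}

\begin{cor}\label{wild}
Assume that $2e<p-1$ and that $k$ is algebraically closed. Let $X$ be a family of surfaces with $X_k$ minimal of Kodaira dimension one. Then the elliptic fibration of $X_k$ has no wild fibre, and its multiple fibres have the same multiplicities as those of $X_{\Kb}$.
\end{cor}

Two things can make plurigenera jump in Kodaira dimension one. The canonical fibration may become inseparable modulo $\pi$, or two of its multiple fibres may specialize to the same fibre. We exclude the first for $e<p-1$, by a version of Newton's method for inseparable equations. To exclude the second, we realize the Galois permutation module on the multiple fibres, up to a trivial factor, as a subquotient of the torsion of an abelian scheme. Raynaud \cite{Ray74} bounds the tame inertia weights of such a module by $e$. A permutation module is self-dual, and for $2e<p-1$ this forces all of its weights to vanish.

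\begin{remark}
For $e<p-1\le 2e$ the method gives an exact formula for the jump; see Remark \ref{formula}. The assumption on the Kodaira dimension in Theorem \ref{higher} cannot simply be dropped, even over $W(k)$; see Remark \ref{fermat}. We make no claim about Kodaira dimension at least two when the dimension is at least three and small compared with $p$.
\end{remark}

\begin{remark}
The closest precedent for our method is Raynaud's work \cite{Ray79} on the $p$-torsion of the Picard scheme for $e<p-1$. By Theorem \ref{main}(2), that familiar bound is not sufficient for plurigenera.
\end{remark}

\section{Proof of the invariance theorems}

We first deduce a base change statement (Proposition \ref{key}) from three properties of a fibration. Subsection \ref{canonical} applies it to the canonical fibration, and the three properties are established in Section \ref{specialization}.

There is a complete discrete valuation ring over $R$ with uniformizer $\pi$ and algebraically closed residue field. Passing to it changes neither $e$ nor the plurigenera. \textbf{In the rest of the paper, $R$ is complete and $k$ is algebraically closed.} We write $\Rb$ for the valuation ring of $\Kb$, and $G_K:=\Gal(\Kb/K)$. A family $X$ is regular and its special fibre is an irreducible principal divisor. Hence $\Pic(X)=\Pic(X_K)$, and we use this to extend line bundles from $X_K$ to $X$.

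\medskip
\noindent\textbf{Set up.} Let $f:X\to Y$ be a morphism of families of relative dimensions $d\ge2$ and $1$, with $f_*\cO_X=\cO_Y$. For $y\in Y(\Kb)$, let $\mu(y)$ be the greatest common divisor of the coefficients of the divisor $f^*y$ on $X_{\Kb}$. Put
\[
S:=\{y\in Y(\Kb)\mid \mu(y)>1\}.
\]
This is a finite $G_K$-set. Let $\spe:Y(\Kb)=Y(\Rb)\to Y(k)$ be the specialization map. It is constant on $G_K$-orbits. Let $\eta$ be the generic point of $Y_k$, and put
\[
Z:=X\times_Y\Spec\widehat{\cO}_{Y,\eta}.
\]
The ring $\widehat{\cO}_{Y,\eta}$ is a discrete valuation ring with uniformizer $\pi$, and $Z$ is proper and flat over it. The closed fibre $X_\eta$ of $Z$ is the generic fibre of $f_k$, so it is integral.

\medskip
\noindent\textbf{Hypotheses.}
\begin{itemize}
\item[(H1)] $f_{k*}\cO_{X_k}=\cO_{Y_k}$.
\item[(H2)] A torsion line bundle on $Z$ which is trivial on $X_\eta$ is trivial.
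\item[(H3)] The map $\spe$ is injective on $S$.
\end{itemize}

We will use two elementary facts. First, on an integral proper scheme over a field, a torsion line bundle with a nonzero section is trivial. Second, let $g:V\to C$ be a morphism from a smooth projective variety to a smooth projective curve with $g_*\cO_V=\cO_C$. If $\Delta$ is a $\QQ$-divisor on $C$ such that $g^*\Delta$ has integer coefficients, then
\begin{equation}\label{floor}
g_*\cO_V(g^*\Delta)=\cO_C(\lfloor\Delta\rfloor).
\end{equation}
Indeed, a local section of the left side is regular on the generic fibre. It is therefore a rational function $\varphi$ on $C$, and the condition on it is $\dv\varphi+\Delta\ge0$.

\begin{prop}\label{key}
Assume \textup{(H1)--(H3)}. Let $L$ be a line bundle on $X$ such that a positive power of $L_K$ is pulled back from $Y_K$. Then there is a sheaf $A$ on $Y$, either zero or invertible, such that
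\[
f_{K*}L_K\simeq A_K\qquad\text{and}\qquad f_{k*}L_k\simeq A_k.
\]
\end{prop}

\begin{proof}
Write $L^n\simeq f^*B$ with $n>0$. The sheaf $f_*L/\pi f_*L$ embeds in $f_{k*}L_k$. So if $f_{k*}L_k=0$, then $f_*L=0$ by Nakayama's lemma and the properness of $Y$, and we take $A=0$.

Suppose that $f_{k*}L_k\ne0$. This sheaf is torsion free, so the torsion line bundle $L|_{X_\eta}$ has a nonzero section and is trivial. By (H2), $L|_Z$ is trivial, and flat base change gives $f_*L\ne0$. Hence $L$ is trivial on the generic fibre of $f_K$, and $A_K:=f_{K*}L_K$ is invertible. Let $A$ be its extension to $Y$.

The divisor of zeros $D$ of the evaluation map $f_K^*A_K\to L_K$ is contained in fibres of $f_K$, and $nD$ is linearly equivalent to a pullback from $Y_K$. A rational function whose divisor is contained in fibres comes from $Y_K$. Therefore $D=f_K^*\Delta$ for an effective $\QQ$-divisor $\Delta$ on $Y_K$. The definition of $A_K$ and \eqref{floor} give $\lfloor\Delta\rfloor=0$. Over $\Kb$, write $\Delta=\sum\delta_y\,y$. Then $0\le\delta_y<1$ and $\delta_y\mu(y)\in\ZZ$, so $\delta_y=0$ for $y\notin S$.

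Let $\overline\Delta$ be the closure of $\Delta$ in $Y$. The support of $f^*\overline\Delta$ does not contain $X_k$, so $f^*\overline\Delta$ is the closure of $D$. Thus $L\simeq f^*A\otimes\cO_X(f^*\overline\Delta)$. Restricting to $X_k$ and using (H1) and \eqref{floor}, we get
\begin{equation}\label{jump}
f_{k*}L_k\simeq A_k(\lfloor\Delta_k\rfloor),\qquad \Delta_k:=\sum_{y\in S}\delta_y\spe(y).
\end{equation}
Finally, $\lfloor\Delta_k\rfloor=0$ by (H3).
\end{proof}

\subsection{The canonical fibration}\label{canonical}

Let $X$ be a family of relative dimension $d\ge2$. Let $f_K:X_K\to C$ be a morphism to a smooth projective curve with $f_{K*}\cO_{X_K}=\cO_C$. Suppose that, for some ample line bundle $B$ on $C$, the extension of $f_K^*B$ to $X$ is nef on $X_k$. In Section \ref{specialization} we prove the following.
\begin{itemize}
\item For any $e$, the morphism $f_K$ extends to a morphism $f:X\to Y$ as in the Set up (Proposition \ref{extend}).
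\item If $e<p-1$, then $f$ satisfies (H1) and (H2) (Corollary \ref{H12}).
\item If $2e<p-1$, then $f$ also satisfies (H3) (Proposition \ref{H3}).
\end{itemize}
We will also use the following special case of Lemma \ref{log}: if $e<p-1$, a torsion line bundle on a family is trivial as soon as it is trivial on the special fibre.

\begin{proof}[Proof of Theorem \ref{higher}]
The case of curves is clear, so let $d\ge2$. If $X_K$ has Kodaira dimension zero, then $\omega$ is torsion. If $P_m(X_k)\neq0$, then $\omega^m$ is trivial on $X_k$, hence on $X$, and both plurigenera equal $1$. Otherwise both vanish. This argument also covers $m=1$.

Suppose that $X_K$ has Kodaira dimension one. Its canonical fibration $f_K:X_K\to C$ satisfies $\omega_{X_K}^n\simeq f_K^*B$ for some $n>0$ and some ample $B$. The results listed above therefore apply. Proposition \ref{key} for $L=\omega^m$ gives a sheaf $A$ on $Y$ with
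\[
P_m(X_K)=h^0(A_K),\qquad P_m(X_k)=h^0(A_k).
\]
We may assume that $A$ is invertible. Let $g$ be the genus of $C$. By Riemann--Roch it suffices to show that $\deg A\ge 2g-1$.

We use Koll\'ar's vanishing theorem \cite[Thm.~10.19]{Kol} on $X_{\Kb}$. It says that if a line bundle $M$ is numerically equivalent to the pullback of an ample $\QQ$-divisor on $C_{\Kb}$, then $H^1(C_{\Kb},f_*(\omega\otimes M))=0$. As $m\ge2$, we can take $M=\omega^{m-1}\otimes f^*\alpha$ for any $\alpha$ of degree zero. Thus $H^1(C_{\Kb},A\otimes\alpha)=0$ for all such $\alpha$. If $\deg A\le 2g-2$, we could choose $\alpha$ with $A\otimes\alpha\simeq\omega_C(-D)$ for an effective divisor $D$. This bundle has nonzero $H^1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(1)}]
We first contract $(-1)$-curves, as in \cite{KU}. We recall the argument, because we are not allowed to extend $R$. Let $E_k\subset X_k$ be a $(-1)$-curve. Its normal bundle has no $H^1$, so it lifts to a relative divisor $E\subset X$. Choose a very ample $H$ on $X$ with $H^1(X_k,nH)=0$ for all $n\ge1$, and put $M:=H+(H\cdot E_k)E$. Adding one copy of $E_k$ at a time shows that $H^1(X_k,nM)=0$ for $n\ge1$. So all sections of $nM$ lift from $X_k$ to $X$. By Castelnuovo's theorem, $M_k$ is semiample and defines the blow-down of $E_k$. It follows that $\Proj\bigoplus_{n\ge0}H^0(X,nM)$ is a family whose special fibre is this blow-down and whose generic fibre is birational to $X_K$. We may therefore assume that $X_k$ contains no $(-1)$-curve.

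If $\omega_{X_k}$ is not nef, it is negative on an irreducible curve, which has nonnegative self-intersection by adjunction. Then all plurigenera of $X_k$ vanish, and so do those of $X_K$.

Assume that $\omega_{X_k}$ is nef, so that $\omega_{X_K}$ is nef too. If $c_1(\omega)^2>0$, both fibres are minimal of general type. Ekedahl \cite[Thm.~II.1.7]{Eke} proved that a minimal surface of general type in characteristic $p>2$ has $H^1(\omega^{-i})=0$ for all $i\ge1$. Our assumption forces $p\ge5$. So $H^1(X_k,\omega^m)=0$ for $m\ge2$ by Serre duality, and all sections of $\omega^m$ lift.

If $c_1(\omega)^2=0$, the classification of surfaces shows that $\omega_{X_K}$ is semiample and that $X_K$ has Kodaira dimension at most one. Theorem \ref{higher} applies, and by its proof only the case of $m=1$ and Kodaira dimension one remains. Kodaira's canonical bundle formula \cite[III.18, V.12]{BHPV} gives
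\begin{equation}\label{kodaira}
\omega_{X_K}\simeq f_K^*(\omega_C\otimes\lambda)\otimes\cO(f_K^*\Delta),\qquad \Delta=\sum_{y\in S}\Bigl(1-\frac1{\mu(y)}\Bigr)y.
\end{equation}
Here $\deg\lambda=\chi(\cO_{X_K})\ge0$, and $\lambda$ is torsion if its degree is zero. By Proposition \ref{key} we must compare $h^0(\omega_{Y/R}\otimes\lambda)$ on the two fibres of $Y$. On each fibre this number is $g-1+\deg\lambda$ if $\lambda$ is nontrivial, and $g$ if $\lambda$ is trivial. By Lemma \ref{log} applied to $Y$, the bundle $\lambda_k$ is trivial if and only if $\lambda_K$ is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wild}]
On $X_k$ the bundle $\omega$ is nef, has square zero and has positive degree. The same then holds on $X_K$, which is thus minimal of Kodaira dimension one. Let $f:X\to Y$ extend its canonical fibration. By (H1), $f_k$ is the canonical fibration of $X_k$.

Let $T$ be the torsion subsheaf of $R^1f_{k*}\cO_{X_k}$. By definition, the wild fibres are those over its support. The formula of Bombieri--Mumford \cite[Thm.~2]{BM} gives
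\[
\deg f_{k*}\omega_{X_k}=2g-2+\chi(\cO_{X_k})+\operatorname{length}T.
\]
By Proposition \ref{key} and \eqref{kodaira}, the left side is $2g-2+\chi(\cO_{X_K})$. Hence $T=0$.

When $T=0$, the same theorem of Bombieri--Mumford says that the map $f_k^*f_{k*}\omega_{X_k}\to\omega_{X_k}$ vanishes along the pullback of $\sum_c(1-1/\mu_c)\,c$, where $\mu_c$ is the multiplicity of the fibre over $c\in Y(k)$. By the proof of Proposition \ref{key}, it vanishes along the pullback of $\sum_{y\in S}(1-1/\mu(y))\spe(y)$. Comparing the two divisors and using (H3) proves the assertion on multiplicities.
\end{proof}

\section{Specialization of fibrations over curves}\label{specialization}

This section proves the three results listed at the start of Subsection \ref{canonical}. None of them involves the canonical bundle.

\subsection{Preliminaries}

The first lemma is well known; compare \cite{Ray79}. We need it over imperfect residue fields, so we include the proof.

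\begin{lemma}\label{log}
Let $O$ be a complete discrete valuation ring of mixed characteristic with uniformizer $\pi$ and ramification index $e<p-1$. Let $Z$ be a proper flat $O$-scheme with closed fibre $Z_0$. If $H^0(Z,\cO_Z)\to H^0(Z_0,\cO_{Z_0})$ is surjective, then the kernel of $\Pic(Z)\to\Pic(Z_0)$ is torsion free.
\end{lemma}

\begin{proof}
By formal GAGA we may work on the $\pi$-adic completion $\widehat Z$. Global units of $Z_0$ lift, so the kernel is $H^1(\widehat Z,1+\pi\cO)$. Since $e<p-1$, the logarithm identifies $1+\pi\cO$ with $\pi\cO\simeq\cO$. The $\pi$-torsion of the $O$-module $H^1(\widehat Z,\cO)$ is the cokernel of $H^0(Z,\cO_Z)\to H^0(Z_0,\cO_{Z_0})$, which is zero.
\end{proof}

All finite group schemes below are commutative. We use two theorems of Raynaud on a finite flat $R$-group scheme $\mathcal V$ killed by $p$.
\begin{itemize}
\item[(R1)] \cite[Cor.~3.4.4]{Ray74} The semisimplification of $\mathcal V(\Kb)\otimes\overline{\FF}_p$ is a sum of tame characters. Suppose that the values of one of them, $\chi$, generate $\FF_{p^r}$. Let $\psi$ be a fundamental character of level $r$; it has order $p^r-1$. Then $\chi=\psi^{a_0+a_1p+\dots+a_{r-1}p^{r-1}}$ with $0\le a_i\le e$.
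\item[(R2)] \cite[Thm.~3.3.3]{Ray74} If $e<p-1$, then $\mathcal V$ is determined by its generic fibre.
\end{itemize}
For a prime $\ell$ and a finite $G_K$-set $\Sigma$, let $\FF_\ell[\Sigma]^0$ be the kernel of the sum map $\FF_\ell[\Sigma]\to\FF_\ell$.

\begin{lemma}\label{weights}
Assume $2e<p-1$. A finite flat $R$-group scheme $\mathcal V$ with $\mathcal V(\Kb)\simeq\FF_\ell[\Sigma]^0$ is constant.
\end{lemma}

\begin{proof}
Since $R$ is strictly henselian, it suffices to show that $\mathcal V$ is \'etale. This is automatic if $\ell\ne p$, so let $\ell=p$.

Suppose that a nontrivial character $\chi$ occurs in $\mathcal V(\Kb)\otimes\overline\FF_p$. The module $\FF_p[\Sigma]$ is self-dual and has the same nontrivial constituents as $\FF_p[\Sigma]^0$. So $\chi^{-1}$ occurs as well. The values of $\chi$ and $\chi^{-1}$ generate the same field $\FF_{p^r}$. By (R1) we can write $\chi=\psi^{\sum a_ip^i}$ and $\chi^{-1}=\psi^{\sum b_ip^i}$ with $0\le a_i,b_i\le e$. Then $\sum(a_i+b_i)p^i$ is divisible by $p^r-1$, while
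\[
0\le\sum_{i=0}^{r-1}(a_i+b_i)p^i\le 2e\,\frac{p^r-1}{p-1}<p^r-1.
\]
So all $a_i$ vanish, contrary to the choice of $\chi$.

Thus $\mathcal V(\Kb)$ is a successive extension of trivial modules $\FF_p$. Taking schematic closures and applying (R2), we see that $\mathcal V$ is a successive extension of copies of $\ZZ/p\ZZ$. Hence it is \'etale.
\end{proof}

\subsection{Extending the fibration}

\begin{prop}\label{extend}
Let $X$ and $f_K:X_K\to C$ be as in Subsection \ref{canonical}. Then $C$ is the generic fibre of a family of curves $Y$ such that $f_K$ extends to a morphism $f:X\to Y$ with $f_*\cO_X=\cO_Y$.
\end{prop}

\begin{proof}
By Hensel's lemma $X(R)\to X(k)$ is surjective. In particular $C$ has a $K$-point. Let $g$ be the genus of $C$.

Suppose that $g>0$, and embed $C$ in its Jacobian $J$. For $\ell\ne p$, the representation $H^1(C_{\Kb},\QQ_\ell)$ is contained in $H^1(X_{\Kb},\QQ_\ell)$, so it is unramified. By the criterion of N\'eron--Ogg--Shafarevich, $J$ extends to an abelian scheme $\mathcal J$. By the N\'eron mapping property, $X_K\to J$ extends to $X\to\mathcal J$ (see \cite[\S1.2, \S7.4]{BLR}). Let $X\xrightarrow{f}Y\to\mathcal J$ be the Stein factorization. Then $Y$ is projective and flat over $R$, with $Y_K=C$.

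The sheaf $\cO_Y/\pi$ embeds in $f_{k*}\cO_{X_k}$, so $Y_k$ is an integral curve. It has arithmetic genus $g$ by flatness. The sum map $Y^g\to\mathcal J$ is proper and dominant, hence surjective. So the Jacobian of the normalization of $Y_k$ surjects onto $\mathcal J_k$, and $Y_k$ has geometric genus at least $g$. Therefore $Y_k$ is smooth.

Suppose now that $g=0$, so that $C\simeq\PP^1_K$. Let $M$ be the extension of $f_K^*\cO(1)$; it is nef on $X_k$. For $x\in X(R)$, let $D_x\in|M|$ be the closure of the fibre of $f_K$ through $x_K$. It is connected and proper over $R$, so its special fibre is connected. Choose $x,x'\in X(R)$ with $x'_k\notin D_x$, and let $H$ be ample on $X$.

Computing on $X_K$ gives $M^2\cdot H^{d-2}=0$. As $M_k$ is nef, every component $T$ of $(D_{x'})_k$ then satisfies $M\cdot T\cdot H^{d-2}=0$. So $T$ is either contained in $(D_x)_k$ or disjoint from it. A component through $x'_k$ is disjoint from it, and by connectedness so are all the others. Hence $D_x\cap D_{x'}=\emptyset$. These two divisors define a morphism $f:X\to Y:=\PP^1_R$ which extends $f_K$ in suitable coordinates. Finally, $f_*\cO_X$ is finite over $\cO_Y$ and contained in its function field, so it equals $\cO_Y$.
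\end{proof}

\subsection{Identifying the Stein factorization of the special fibre}

The next lemma lifts a root of a polynomial whose derivative may vanish modulo $\pi$. We vary the polynomial along with the root.

\begin{lemma}\label{newton}
Let $O$ be a complete discrete valuation ring of mixed characteristic with uniformizer $\pi$, residue field $\kappa$ and ramification index $e<p-1$. Let $Z$ be a proper flat $O$-scheme with closed fibre $Z_0$ and with $H^0(Z,\cO_Z)=O$. If $\kappa':=H^0(Z_0,\cO_{Z_0})$ is a field generated over $\kappa$ by one element $\sigma$, then $\kappa'=\kappa$.
\end{lemma}

\begin{proof}
Put $q:=[\kappa':\kappa]$. Let $\mathcal P$ be the set of monic polynomials $\Phi\in O[T]$ lifting the minimal polynomial of $\sigma$. For $\Phi\in\mathcal P$, let $\delta=\delta(\Phi)$ be the least valuation of a coefficient of $\Phi'$. Then $\delta\le v(q)$. The reduction of $\pi^{-\delta}\Phi'$ is nonzero and has degree less than $q$, so it does not vanish at $\sigma$. Consequently, if $s$ is a local section of $\cO_Z$ lifting $\sigma$, then $\pi^{-\delta}\Phi'(s)$ is a unit modulo $\pi$.

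We claim that, for any local section $z$ and any $n\ge1$,
\begin{equation}\label{taylor}
\Phi(s+\pi^nz)\equiv\Phi(s)+\pi^n\Phi'(s)z\pmod{\pi^{n+\delta+1}}.
\end{equation}
Let $\Phi^{[j]}:=\Phi^{(j)}/j!$. The polynomial $j\Phi^{[j]}=(\Phi')^{[j-1]}$ is divisible by $\pi^\delta$. So the $j$th term of the Taylor expansion is divisible by $\pi^{\delta-v(j)+nj}$. For $j\ge2$ we have $j-1>v(j)$. This is clear if $p\nmid j$. If $p^a$ exactly divides $j$ with $a\ge1$, then $j-1\ge a(p-1)>ae$. Hence $\delta-v(j)+nj>\delta+n$, which proves \eqref{taylor}.

Cover $Z$ by finitely many affine open sets $U_i$. Suppose that we have lifts $s_i\in\cO(U_i)$ of $\sigma$ which agree modulo $\pi^n$ on overlaps. Such lifts exist for $n=1$. We will change them by multiples of $\pi^n$ so that they agree modulo $\pi^{n+1}$.

We first find $\Phi\in\mathcal P$ such that
\begin{equation}\label{approx}
\Phi(s_i)\equiv0\pmod{\pi^{n+\delta(\Phi)}}\qquad\text{for all }i.
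\end{equation}
Start with any $\Phi\in\mathcal P$. If \eqref{approx} fails, let $\nu$ be the largest integer such that $\pi^\nu$ divides every $\Phi(s_i)$. Then $1\le\nu<n+\delta(\Phi)$. By \eqref{taylor}, the sections $\Phi(s_i)$ agree modulo $\pi^{n+\delta(\Phi)}$. So the reductions of the sections $\pi^{-\nu}\Phi(s_i)$ glue to an element of $\kappa'$. Write this element as $\Psi(\sigma)$, with $\Psi\in O[T]$ of degree less than $q$. Then $\Phi-\pi^\nu\Psi$ lies in $\mathcal P$, and its values at the $s_i$ are divisible by $\pi^{\nu+1}$. Since $n+\delta\le n+v(q)$ on all of $\mathcal P$, finitely many such replacements lead to \eqref{approx}.

By \eqref{taylor} and \eqref{approx} we can choose $z_i\in\cO(U_i)$ such that $s_i':=s_i+\pi^nz_i$ satisfies $\Phi(s_i')\equiv0\pmod{\pi^{n+\delta+1}}$. On $U_i\cap U_j$ write $s_j'=s_i'+\pi^nz$. Applying \eqref{taylor} at $s_i'$ gives $\pi^n\Phi'(s_i')z\equiv0\pmod{\pi^{n+\delta+1}}$. So $\pi$ divides $z$, as required.

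By induction, $\sigma$ lifts to $\varprojlim_nH^0(Z,\cO_Z/\pi^n)$. This ring equals $O$ by the theorem on formal functions. Hence $\sigma\in\kappa$.
\end{proof}

\begin{cor}\label{H12}
If $e<p-1$, every $f$ as in the Set up satisfies \textup{(H1)} and \textup{(H2)}.
\end{cor}

\begin{proof}
Let $\kappa$ be the function field of $Y_k$, and let $\kappa':=H^0(X_\eta,\cO)$. As $X_\eta$ is integral and geometrically connected, $\kappa'$ is a finite purely inseparable extension of $\kappa$. Since $\kappa$ is a function field in one variable over a perfect field, we have $\kappa'=\kappa(t^{1/q})$, where $t$ is a separating variable and $q=[\kappa':\kappa]$. Flat base change gives $H^0(Z,\cO_Z)=\widehat\cO_{Y,\eta}$. So $\kappa'=\kappa$ by Lemma \ref{newton}.

The finite part of the Stein factorization of $f_k$ is therefore birational onto the smooth curve $Y_k$. This proves (H1). Property (H2) now follows from Lemma \ref{log}.
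\end{proof}

\subsection{Separating the multiple fibres}

In this subsection we assume $2e<p-1$. We first treat coverings of curves, and then cut $X$ down to a curve.

\begin{defn}
Let $h:\Gamma\to Y$ be a finite surjective morphism of families of curves, and let $\ell$ be a prime. A finite $G_K$-stable subset $\Sigma\subset Y(\Kb)$ is \emph{$\ell$-admissible} for $h$ if the following hold.
\begin{itemize}
\item[(a)] For every $y\in\Sigma$, the divisor $h^*y$ is divisible by $\ell$.
\item[(b)] The field $\Kb(\Gamma)$ contains no cyclic extension of $\Kb(Y)$ of degree $\ell$ which is unramified outside $\Sigma$.
\end{itemize}
\end{defn}

\begin{lemma}\label{oneprime}
If $\Sigma$ is $\ell$-admissible, then $\spe$ is injective on $\Sigma$. In particular $\Sigma\subset Y(K)$.
\end{lemma}

\begin{proof}
Let $M\subset\Kb(Y)^\times/\Kb(Y)^{\times\ell}$ consist of the classes of functions whose divisor is divisible by $\ell$ outside $\Sigma$. Taking divisors modulo $\ell$ gives a $G_K$-equivariant map $M\to\FF_\ell[\Sigma]^0$. It is surjective because $\Pic^0(Y_{\Kb})$ is divisible. Let $M_0$ be its kernel.

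Let $J:=\Pic^0_{\Gamma/R}$, an abelian scheme. By (a) we have an equivariant homomorphism
\[
c:M\to J[\ell](\Kb),\qquad \varphi\mapsto\bigl[\tfrac1\ell\dv(h^*\varphi)\bigr].
\]
If $c(\varphi)=0$, then $h^*\varphi$ is an $\ell$th power. So $c$ is injective by (b). Let $\mathcal M$ and $\mathcal M_0$ be the schematic closures of $c(M)$ and $c(M_0)$ in $J[\ell]$. The finite flat group scheme $\mathcal M/\mathcal M_0$ has generic fibre $\FF_\ell[\Sigma]^0$, so it is constant by Lemma \ref{weights}.

Suppose that $y\ne y'$ are points of $\Sigma$ with $\spe(y)=\spe(y')$. Then $[y-y']\in\Pic^0_{Y/R}(\Rb)$ reduces to zero. Multiplication by $\ell$ on $\Pic^0_{Y/R}$ is finite flat, so $[y-y']=\ell[B]$ for some class $[B]$ which also reduces to zero. Choose $\varphi$ with $\dv\varphi=y-y'-\ell B$. Then
\[
c(\varphi)=\bigl[\tfrac1\ell h^*y-\tfrac1\ell h^*y'\bigr]-h^*[B].
\]
The divisors $\frac1\ell h^*y$ and $\frac1\ell h^*y'$ both specialize to $\frac1\ell h_k^*\spe(y)$. Hence $c(\varphi)\in\mathcal M(\Rb)$ reduces to zero. Its image in the constant group scheme $\mathcal M/\mathcal M_0$ is therefore zero. But this image is $y-y'\ne0$, a contradiction.

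The last assertion holds because $\spe$ is constant on $G_K$-orbits.
\end{proof}

Fibres with coprime multiplicities require one more step.

\begin{lemma}\label{twoprimes}
Assume that $h_k$ is separable. Let $\ell\neq\ell'$ be primes with $\ell\ne p$. Let $y_1\in Y(K)$ be a point such that $h^*y_1$ is divisible by $\ell$, and let $\Sigma$ be $\ell'$-admissible. Then $\spe(y_2)\ne\spe(y_1)$ for every $y_2\in\Sigma\smallsetminus\{y_1\}$.
\end{lemma}

\begin{proof}
View $y_1$ as a section of $Y$. Since $h_k$ is separable, we can choose sections $z_1,\dots,z_{\ell-1}$ over which $h$ is \'etale, disjoint from each other and from $y_1$. The divisor $y_1+\sum z_j$ has degree $\ell$, and $\Pic^0_{Y/R}(R)$ is $\ell$-divisible. So $\cO_Y(y_1+\sum z_j)\simeq Q^\ell$ for a line bundle $Q$. Let $\rho:Y'\to Y$ be the associated cyclic cover of degree $\ell$.

On $\Gamma$ we have $h^*y_1=\ell D$ for an effective divisor $D$. Hence $(h^*Q(-D))^\ell\simeq\cO_\Gamma(\sum h^*z_j)$, which defines a cyclic cover $\Gamma'\to\Gamma$ of degree $\ell$. Both covers have degree prime to $p$, and their branch divisors are nonempty and \'etale over $R$. So $Y'$ and $\Gamma'$ are families of curves. The function field of $\Gamma'$ is the compositum of those of $\Gamma$ and $Y'$. We thus obtain a finite surjective morphism $h':\Gamma'\to Y'$ lying over $h$.

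We claim that $\Sigma':=\rho^{-1}(\Sigma)$ is $\ell'$-admissible for $h'$. Condition (a) holds because the ramification indices of $\rho$ are prime to $\ell'$. For (b), put $F:=\Kb(Y)$ and $F':=\Kb(Y')$, and let $\Omega$ be the Galois closure of $\Kb(\Gamma)/F$. At $z_1$ the extension $\Omega/F$ is unramified and $F'/F$ is totally ramified. Hence $\Gal(\Omega F'/F')=\Gal(\Omega/F)$. Any cyclic subextension of $\Kb(\Gamma')/F'$ of degree $\ell'$ therefore has the form $F_0F'$, where $F_0\subset\Kb(\Gamma)$ is cyclic of degree $\ell'$ over $F$. By (b) for $\Sigma$, the extension $F_0/F$ ramifies at some $y\notin\Sigma$. Since $\ell\ne\ell'$, the extension $F_0F'/F'$ ramifies at the points above $y$. This proves the claim.

Suppose that $\spe(y_2)=\spe(y_1)$. Then $y_2$ is none of the $z_j$, and $y_2\ne y_1$. So $y_2$ has $\ell\ge2$ preimages in $\Sigma'$. All of them specialize to the unique point of $Y'_k$ above $\spe(y_1)$. This contradicts Lemma \ref{oneprime} for $h'$.
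\end{proof}

\begin{prop}\label{H3}
If $2e<p-1$, every $f$ as in the Set up satisfies \textup{(H3)}.
\end{prop}

\begin{proof}
By (H1), the field $k(Y_k)$ is algebraically closed in $k(X_k)$, so $df_k\ne0$. Embed $X$ in a projective space over $R$. By Bertini's theorem, a general linear subspace $\Lambda_k$ of codimension $d-1$ meets $X_k$ transversally in a connected curve. The restriction of $df_k$ to this curve is nonzero. Indeed, the pairs $(x,\Lambda_k)$ with $x\in X_k\cap\Lambda_k$ form an irreducible variety which surjects onto the Grassmannian. The pairs for which $T_xX_k\cap T_x\Lambda_k$ is a line not killed by $df_k$ form a nonempty open subset of it.

Lift $\Lambda_k$ to a linear subspace $\Lambda$ over $R$. Then $\Gamma:=X\cap\Lambda$ is a family of curves, $h:=f|_\Gamma$ is finite and surjective, and $h_k$ is separable.

For a prime $\ell$, put $S_\ell:=\{y\in S\mid \ell\text{ divides }\mu(y)\}$. We claim that $S_\ell$ is $\ell$-admissible for $h$. Condition (a) is clear. For (b), let $\Kb(Y)(\varphi^{1/\ell})$ be an extension of degree $\ell$ unramified outside $S_\ell$. Then $\dv(f^*\varphi)$ is divisible by $\ell$, so extracting an $\ell$th root of $f^*\varphi$ gives an \'etale cover $\widetilde X\to X_{\Kb}$ of degree $\ell$. It is irreducible, because $\Kb(Y)$ is algebraically closed in $\Kb(X)$. The preimage of $\Gamma_{\Kb}$ in $\widetilde X$ is the preimage of a linear subspace of codimension $d-1$ under a finite map from a $d$-dimensional projective variety. It is therefore connected \cite[Thm.~3.3.3]{Laz}. Hence $h^*\varphi$ is not an $\ell$th power, which proves (b).

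By Lemma \ref{oneprime}, $\spe$ is injective on each $S_\ell$, and $S\subset Y(K)$. Suppose that two distinct points $y_1,y_2\in S$ have the same specialization. Then $y_1\in S_\ell$ and $y_2\in S_{\ell'}$ for distinct primes $\ell$ and $\ell'$. After exchanging the two points we may assume $\ell\ne p$. This contradicts Lemma \ref{twoprimes}.
\end{proof}

\section{Relation with the classical counterexamples}

It remains to prove Theorem \ref{main}(2). Katsura--Ueno \cite{KU} obtained jumping plurigenera from quotients of the product of an elliptic curve and another curve by a cyclic group. We follow their construction. To reach every ring with $2e\ge p-1$, we replace the cyclic group by a group scheme which need not be \'etale.

\begin{lemma}\label{group}
Assume $2e\ge p-1$. There are an elliptic curve $E$ over $R$, a finite flat subgroup scheme $G\subset E$ of order $p$, and an action of $G$ on $\PP^1_R$ with the following properties. The action is free on a $G$-stable open subscheme $U$ meeting the special fibre. The group $G(\Kb)$ has exactly two fixed points in $\PP^1(\Kb)$, and they have the same specialization.
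\end{lemma}

\begin{proof}
The canonical lift of an ordinary elliptic curve contains the constant group $\ZZ/p\ZZ$. For $p=2$ we take this group and let it act by $s\mapsto1/s$. The fixed points are $\pm1$.

Let $p$ be odd. Let $U\subset\mathrm{PGL}_{2,R}$ be the group of classes of invertible matrices $\left(\begin{smallmatrix}a&\pi b\\ b&a\end{smallmatrix}\right)$. As a scheme, $U$ is the open subset of $\PP^1_R$ where $a^2-\pi b^2$ is invertible. Its action on $\PP^1_R$ extends its translation action on itself. Over $\Kb$, the coordinate $(a+b\sqrt\pi)/(a-b\sqrt\pi)$ identifies this action with the usual action of $\mathbf G_m$ on $\PP^1$. The fixed points are $(\pm\sqrt\pi:1)$, and both specialize to $(0:1)$.

In the coordinate $z=b/a$, the points of $U[p](\Kb)$ are
\[
z_\zeta=\frac{\zeta-1}{(\zeta+1)\sqrt\pi},\qquad \zeta^p=1.
\]
For $\zeta\ne1$ we have $v(z_\zeta)=\frac e{p-1}-\frac12\ge0$. So these points lie in $U(\Rb)$. Their closure $G=\Spec R[z]/\prod_\zeta(z-z_\zeta)$ is a finite flat subgroup scheme of $U$ of order $p$. Put $w:=(p-1)/2$. The cotangent module of $G$ along the unit section has length $\sum_{\zeta\neq1}v(z_\zeta)=e-w$.

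By Tate--Oort \cite[Thm.~2]{TO}, a group scheme of order $p$ over $R$ has the form $\Spec R[x]/(x^p-\alpha x)$, and is determined by $\alpha$ up to $(p-1)$th powers of units. Every unit of $R$ is such a power. So the group scheme is determined by the length $v(\alpha)$ of its cotangent module. It therefore suffices to find an elliptic curve with a subgroup of order $p$ for which this length is $e-w$.

If $e=w$, take the subgroup $\ZZ/p\ZZ$ of a canonical lift. Suppose $e>w$. The Hasse invariant has simple zeros, so a supersingular curve has a lift $E$ over $R$ whose Hasse invariant has valuation $w$. We have $w<p(e-w)$, that is, $w/e<p/(p+1)$. By the theorem of Lubin and Katz \cite[Thm.~3.10.7]{Katz}, $E$ has a canonical subgroup of order $p$. Its nonzero points lie in the formal group and have valuation $(e-w)/(p-1)$. Its cotangent module thus has length $e-w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(2)}]
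Take $E$, $G$ and $U$ as in Lemma \ref{group}, and consider
\[
f_0:X_0:=(E\times_R\PP^1_R)/G\longrightarrow Y_0:=\PP^1_R/G,
\]
where $G$ acts diagonally on the product. The scheme $X_0$ is a $\PP^1$-bundle over $E/G$, so it is a family. The special fibre of $Y_0$ is integral, because $\cO_{Y_0}/\pi$ embeds in the direct image of $\cO_{\PP^1_k}$. It has arithmetic genus zero, so $Y_0\simeq\PP^1_R$. Over $U/G$ the map $f_0$ is an $E$-torsor, hence smooth. Over $\Kb$ its only singular fibres are two smooth elliptic curves of multiplicity $p$. They lie over two points with the same specialization $c\notin U/G$.

Choose $n\ge\max(N,4)$ prime to $p$. Let $Y\to Y_0$ be a cyclic cover of degree $n$, totally ramified along $n$ disjoint sections of $U/G$ and \'etale elsewhere. Then $Y$ is a family of curves of genus $g\ge2$. Put $X:=X_0\times_{Y_0}Y$, with projection $f:X\to Y$. Over $U/G$ the map $f$ is smooth, and away from the branch sections $X\to X_0$ is \'etale. Hence $X$ is a family.

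The fibration $f_{\Kb}$ has $2n$ multiple fibres, all of multiplicity $p$. Two of them specialize to each of the points $c_1,\dots,c_n$ above $c$. All its reduced fibres are smooth, so $\chi(\cO_{X_K})=0$. Taking closures in \eqref{kodaira} gives
\[
\omega\simeq f^*A\otimes\cO_X(f^*\overline\Delta),\qquad \deg A=2g-2,\qquad \overline\Delta|_{Y_k}=2\Bigl(1-\frac1p\Bigr)\sum_{j=1}^nc_j.
\]
In particular both fibres of $X$ are minimal of Kodaira dimension one.

Let $m\ge2$ and put $\theta:=m(1-1/p)$. We use \eqref{floor} on $X_K$, and we pull back sections from $Y_k$ to $X_k$. Riemann--Roch then gives
\begin{align*}
P_m(X_K)&=(2m-1)(g-1)+2n\lfloor\theta\rfloor,\\
P_m(X_k)&\ge(2m-1)(g-1)+n\lfloor2\theta\rfloor.
\end{align*}
If $m\equiv r\pmod p$ with $1\le r\le p/2$, the fractional part of $\theta$ is $1-r/p\ge1/2$. Then $\lfloor2\theta\rfloor=2\lfloor\theta\rfloor+1$, and so $P_m(X_k)-P_m(X_K)\ge n\ge N$.
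\end{proof}

\begin{remark}\label{formula}
For $e<p-1$, collisions of multiple fibres account for the whole jump. Indeed, the proof of \eqref{jump} uses only (H1) and (H2). So if $X$ is a family of minimal surfaces of Kodaira dimension one and $m\ge2$, then \eqref{jump}, \eqref{kodaira} and the degree bound in the proof of Theorem \ref{higher} give
\[
P_m(X_k)-P_m(X_K)=\sum_{c\in Y(k)}\Biggl\lfloor\sum_{y\in S,\ \spe(y)=c}\Bigl\{-\frac m{\mu(y)}\Bigr\}\Biggr\rfloor,
\]
where braces denote the fractional part. In Brivio's examples \cite{Bri20} it is (H1) that fails. They start from a nontrivial $p$-power torsion line bundle on an elliptic curve which is trivial modulo $\pi$. Such a bundle exists over $W(k)[\zeta_p]$, so the bound $e<p-1$ in Corollary \ref{H12} cannot be weakened to $e\le p-1$.
\end{remark}

\begin{remark}\label{fermat}
A similar quotient shows that Theorem \ref{higher} needs some restriction on the Kodaira dimension. Let $p$ be odd, $R=W(k)$ and $a=2p+1$. Let $T\subset\PP^{p-1}_R$ be the smooth hypersurface defined by $F=x_1^a+\dots+x_p^a$, so that $\omega_T\simeq\cO(p+1)$. Let $G=\ZZ/p\ZZ$ permute the coordinates cyclically and act by translations on a canonical lift $E$. Then $X:=(E\times_RT)/G$ is a family of relative dimension $p-1$ with $\omega$ semiample, and its fibres have Kodaira dimension $p-2$.

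Let $m\ge2$ with $m\equiv1\pmod p$, and put $n=m(p+1)$. Let $V_j$ be the module of forms of degree $j$, and put $M:=V_n/FV_{n-a}$. The $m$-canonical forms on $X_K$ and on $X_k$ are $M[1/p]^G$ and $(M/p)^G$ respectively. So $P_m(X_k)-P_m(X_K)=\dim_kH^1(G,M)$. The $V_j$ are permutation modules, so $H^1(G,V_j)=0$. Since $F$ is a trace, multiplication by $F$ is zero on $H^2$. Thus $H^1(G,M)\simeq H^2(G,V_{n-a})$. This group is one-dimensional over $k$, spanned by $(x_1\cdots x_p)^{(n-a)/p}$. Hence $P_m(X_k)=P_m(X_K)+1$.
\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{BHPV}
Wolf Barth, Klaus Hulek, Chris Peters, and Antonius Van de Ven, \textit{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BBS}
Fabio Bernasconi, Iacopo Brivio, and Liam Stigant, \textit{Abundance theorem for threefolds in mixed characteristic}, arXiv:2111.08970.

\bibitem{BM}
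Enrico Bombieri and David Mumford, \textit{Enriques' classification of surfaces in char.~$p$, II}, in Complex analysis and algebraic geometry, Iwanami Shoten, 1977.

\bibitem{BLR}
Siegfried Bosch, Werner L\"utkebohmert, and Michel Raynaud, \textit{N\'eron models}, Springer, 1990.

\bibitem{Bri20}
Iacopo Brivio, \textit{Invariance of plurigenera fails in positive and mixed characteristic}, arXiv:2011.10226.

\bibitem{Bri22}
Iacopo Brivio, \textit{Invariance of plurigenera and good minimal models}, arXiv:2207.08107.

\bibitem{EH}
Andrew Egbert and Christopher Hacon, \textit{Invariance of certain plurigenera for surfaces in mixed characteristics}, arXiv:1609.08709.

\bibitem{Eke}
Torsten Ekedahl, \textit{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES 67 (1988).

\bibitem{Iit}
Shigeru Iitaka, \textit{Deformations of compact complex surfaces II}, J. Math. Soc. Japan 22 (1970).

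\bibitem{KU}
Toshiyuki Katsura and Kenji Ueno, \textit{On elliptic surfaces in characteristic $p$}, Math. Ann. 272 (1985).

\bibitem{Katz}
Nicholas Katz, \textit{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.

\bibitem{Kol}
J\'anos Koll\'ar, \textit{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem{Lang}
William Lang, \textit{On Enriques surfaces in characteristic $p$, I}, Math. Ann. 265 (1983).

\bibitem{Laz}
Robert Lazarsfeld, \textit{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Lev}
Marc Levine, \textit{Pluri-canonical divisors on K\"ahler manifolds}, Invent. Math. 74 (1983).

\bibitem{Ray74}
Michel Raynaud, \textit{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem{Ray79}
Michel Raynaud, \textit{``$p$-torsion'' du sch\'ema de Picard}, Ast\'erisque 64 (1979).

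\bibitem{Siu}
Yum-Tong Siu, \textit{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex geometry, Springer, 2002.

\bibitem{Suh}
Junecue Suh, \textit{Plurigenera of general type surfaces in mixed characteristic}, Compos. Math. 144 (2008).

\bibitem{TO}
John Tate and Frans Oort, \textit{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) 3 (1970).

\end{thebibliography}
\end{document}
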